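\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\SL}{SL}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Fr}{\mathbf F}
\newcommand{\eps}{\varepsilon}

\title[Model companions for measure-preserving actions]{Model companions for measure-preserving actions: a characterization of approximate treeability, and the first counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goldbring, Seward and Tucker-Drob proved that the p.m.p.\ actions of an approximately treeable group have a model companion. We sharpen this to an equivalence: a group is approximately treeable if and only if the model companion exists with a modulus independent of the number of variables. We then give the first groups for which the model companion does not exist. They include $\Fr_2\times\Fr_2$, some hyperbolic right-angled Coxeter groups, all higher-rank lattices and all non-exact groups. Existence is a measure equivalence invariant. For right-angled Artin groups and mapping class groups it is equivalent to approximate treeability.
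\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and $T_\Gamma$ the theory, in continuous logic, of its probability-measure-preserving (p.m.p.) actions. The \emph{model companion $T_\Gamma^*$ exists} if the existentially closed (e.c.) actions form an axiomatizable class.

\subsection*{Previous results}
Existence was proved for amenable groups by Berenstein and Henson (see \cite{GST}), and for free groups by Berenstein, Henson and Ibarluc\'ia \cite{BHI}. The strongest result we know of is the theorem of Goldbring, Seward and Tucker-Drob \cite{GST}: $T_\Gamma^*$ exists if $\Gamma$ is \emph{approximately treeable}. This means that for every finite $S\subseteq\Gamma$ and $\eps>0$ there is an invariant random forest on $\Gamma$ in which $S$ lies in one component with probability greater than $1-\eps$. They ask for which groups $T_\Gamma^*$ exists, and note that no negative example is known. The existence question is still recorded as open in \cite{Ib} (August 2026).

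\subsection*{New results}
Alphabets $A,B$ are always finite, and $\Gamma$ acts on $A^\Gamma$ by $(ga)(h)=a(g^{-1}h)$. We write $\|\cdot\|$ for total variation distance, and $\|\cdot\|_S$ for the distance between the marginals on a finite set $S$. A \emph{kernel} over a p.m.p.\ action on a standard space $(X,\mu)$ is a measurable map $\kappa:X\to\Prob(A^\Gamma)$. Put
\[
d_S(\kappa,\lambda)=\int\|\kappa_x-\lambda_x\|_S\,d\mu,\qquad
\df_F(\kappa)=\max_{g\in F}\int\|\kappa_{gx}-g\kappa_x\|_F\,d\mu .
\]
A pair $(F,C)$, with $F\subseteq\Gamma$ finite and $C>0$, is a \emph{modulus} for $(A,S,\eps)$ if for every kernel $\kappa$ with alphabet $A$, over any action, there is an equivariant kernel $\lambda$ with
\[
d_S(\kappa,\lambda)\le\eps+C\df_F(\kappa).
\]
Call $\Gamma$ \emph{kernel stable} if every $(A,S,\eps)$ with $\eps>0$ has a modulus. For $\alpha:X\to A$ write $\alpha_S(x)=(\alpha(s^{-1}x))_{s\in S}$.

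\begin{main}\label{A}
Let $\Gamma$ be a countable group.
\begin{enumerate}
\item $T_\Gamma^*$ exists if and only if $\Gamma$ is kernel stable. In that case, choose a modulus $(F,C)$ for each $(A,S,\eps)$. Then $T_\Gamma^*$ is axiomatized over $T_\Gamma$ by the following conditions, one for each $(A,S,\eps)$ and each $k:B\to\Prob(A^\Gamma)$: for all $\beta:X\to B$,
\begin{equation}\label{ax}
\inf_{\alpha:X\to A}\Big\|(\beta,\alpha_S)_*\mu-\int\delta_{\beta(x)}\otimes k_{\beta(x)}|_S\,d\mu\Big\|\le\eps+C\df_F(k\circ\beta).
\end{equation}
\item Moduli exist and can be chosen independently of the alphabet $A$ if and only if $\Gamma$ is approximately treeable.
\end{enumerate}
\end{main}

Theorem \ref{A} contains the main theorem of \cite{GST}. It strengthens the conclusion, with moduli read off directly from the random forest, and it shows that the stronger conclusion characterizes approximate treeability. The next theorem shows that the model companion can fail to exist altogether.

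\begin{main}\label{B}
For every $p\ge4$ there is $q(p)$ with the following property. If $\Gamma$ contains a graph product, over a $p$-cycle, of groups with at least $q(p)$ elements each, then $T_\Gamma^*$ does not exist. In particular it does not exist for $\Fr_2\times\Fr_2$, or for certain word-hyperbolic right-angled Coxeter groups.
\end{main}

Thus existence is preserved neither by extensions nor by quotients. Both questions were raised in \cite[\S\S5.3--5.4]{GST}.

Following \cite{DKLT}, call $\Lambda$ a \emph{measure subgroup} of $\Gamma$ if the two groups have commuting free measure-preserving actions on a nonzero standard $\sigma$-finite space, both with measurable fundamental domains, that of $\Gamma$ having finite measure.

\begin{main}\label{C}
If $T_\Gamma^*$ exists and $\Lambda$ is a measure subgroup of $\Gamma$, then $T_\Lambda^*$ exists. In particular, existence is a measure equivalence invariant.
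\end{main}

\begin{main}\label{D}
Suppose that $T_\Gamma^*$ exists. Then:
\begin{enumerate}
\item $\Gamma$ is exact;
\item the restriction $H^2(\Gamma,\R)\to H^2(\Lambda,\R)$ is zero for every subgroup $\Lambda$ with relative property \textup{(T)} in $\Gamma$.
\end{enumerate}
\end{main}

\begin{maincor}\label{E}
\leavevmode
\begin{enumerate}
\item For a right-angled Artin group, or any graph product of infinite amenable groups over a finite graph, $T_\Gamma^*$ exists if and only if the graph is chordal.
\item For the mapping class group of the orientable surface of genus $g$ with $n$ punctures, $T_\Gamma^*$ exists if and only if $3g-3+n\le1$.
\item $T_{\Gamma_1\times\Gamma_2}^*$ exists if and only if one factor is amenable and the model companion exists for the other.
\item $T_\Gamma^*$ does not exist for any lattice in a connected semisimple Lie group with finite center and real rank at least $2$.
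\end{enumerate}
In the classes \textup{(1)} and \textup{(2)}, $T_\Gamma^*$ exists if and only if $\Gamma$ is approximately treeable.
\end{maincor}

We do not decide whether this last equivalence holds for all groups. By Theorem \ref{A}, that is the question whether moduli can always be made independent of the alphabet.

\subsection*{Facts used from \cite{GST}}
Let $\mathcal M(B)$ be the space of invariant probability measures on $B^\Gamma$.
\begin{itemize}
\item[(G1)] (\S3.1) An action $X$ is e.c.\ if and only if for every extension $Y\to X$, all $\beta:X\to B$ and $\alpha':Y\to A$, and every finite $S$, the law of $(\beta,\alpha'_S)$ is a limit of laws of $(\beta,\alpha_S)$ with $\alpha:X\to A$.
\item[(G2)] (\S5.5) $T_\Gamma^*$ exists if and only if all projections $\mathcal M(B\times A)\to\mathcal M(B)$ are open. Equivalently, whenever $\nu_n\to\nu$, every invariant lift of $\nu$ is a limit of invariant lifts of the $\nu_n$.
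\item[(G3)] (\S\S5.3, 5.4, 7.1) Existence of the model companion passes to subgroups. Both existence and approximate treeability pass from a normal subgroup with amenable quotient to the whole group.
\end{itemize}

\section{Kernel stability: proof of Theorem \ref{A}(1)}

A sequence of kernels $\kappa^n$ with a fixed alphabet, over actions $X_n$, is \emph{asymptotically equivariant} if $\df_F(\kappa^n)\to0$ for every finite $F$. Since $d_S\le1$, a diagonal argument shows that $\Gamma$ is kernel stable exactly when every such sequence admits equivariant $\lambda^n$ with $d_S(\kappa^n,\lambda^n)\to0$ for every finite $S$. Note also that
\begin{equation}\label{near}
\df_F(\kappa)\le d_F(\kappa,\lambda)+d_{F^{-1}F}(\kappa,\lambda)\qquad\text{if $\lambda$ is equivariant.}
\end{equation}

\emph{Stability implies openness.}
Let $\nu_n\to\nu$ in $\mathcal M(B)$ and let $m=\int\delta_y\otimes\lambda_y\,d\nu$ be an invariant lift of $\nu$. Choose locally constant $\kappa^j:B^\Gamma\to\Prob(A^\Gamma)$ with $d_F(\kappa^j,\lambda)\to0$ over $\nu$ for all $F$. By \eqref{near}, their defects over $\nu$ tend to zero. For fixed $j$, the defects of $\kappa^j$ over $\nu'$ and the measure $\int\delta_y\otimes\kappa^j_y\,d\nu'$ depend continuously on $\nu'$. Hence, if $j(n)\to\infty$ slowly enough, the kernels $\kappa^{j(n)}$ over $\nu_n$ are asymptotically equivariant and $\int\delta_y\otimes\kappa_y^{j(n)}\,d\nu_n\to m$. Replacing them by nearby equivariant kernels gives invariant lifts of $\nu_n$ converging to $m$.

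\emph{Openness implies stability.}
Otherwise there are $S$, $\eps>0$ and an asymptotically equivariant sequence $\kappa^n$ over $(X_n,\mu_n)$ with $d_S(\kappa^n,\lambda)\ge\eps$ for all equivariant $\lambda$. The $S$-marginals of equivariant kernels form a nonempty convex subset of $L^1(X_n;\ell^1(A^S))$, at norm distance at least $2\eps$ from that of $\kappa^n$. Separate by the Hahn--Banach theorem, and round the separating function to a fixed finite $(\eps/2)$-net $B\subseteq[-1,1]^{A^S}$. We get $f_n:X_n\to B$ with
\begin{equation}\label{sep}
\int\langle f_n(x),\lambda_x|_S\rangle\,d\mu_n\ge\int\langle f_n(x),\kappa^n_x|_S\rangle\,d\mu_n+\eps
\end{equation}
for all equivariant $\lambda$.

Define $y_n:X_n\to B^\Gamma$ by $y_n(x)(g)=f_n(g^{-1}x)$, and let $\nu_n$ be its law. Along a subsequence, $m_n=\int\delta_{y_n(x)}\otimes\kappa_x^n\,d\mu_n$ converges to a measure $m$, which is invariant by asymptotic equivariance. Openness gives invariant lifts $m_n'$ of $\nu_n$ converging to $m$. The disintegration of $m_n'$, composed with $y_n$, is an equivariant kernel over $X_n$. By \eqref{sep}, the integrals of the continuous function $(y,a)\mapsto y(1)(a|_S)$ against $m_n$ and $m_n'$ differ by at least $\eps$. This is a contradiction. By (G2), the first assertion follows.

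\emph{The axioms.}
The quantity $\df_F(k\circ\beta)$ is a maximum of linear combinations of the numbers $\mu\{x:\beta(x)=b,\ \beta(gx)=b'\}$. So \eqref{ax} is a $\forall\exists$-condition.

Suppose $X$ is e.c. Apply the modulus to $k\circ\beta$ on the standard factor generated by $\beta$, and pull the resulting equivariant kernel $\lambda$ back to $X$. In the extension $(X\times A^\Gamma,\int\delta_x\otimes\lambda_x\,d\mu)$, the map $\alpha'(x,a)=a(1)$ satisfies the bound in \eqref{ax}. By (G1), $X$ satisfies \eqref{ax}.

Conversely, suppose $X$ satisfies the axioms, and let $Y,\beta,\alpha',S$ be as in (G1). The conditional law $\lambda_x$ of $\alpha'_\Gamma$ given $x\in X$ is equivariant. Approximate it in $d_{S\cup F\cup F^{-1}F}$ by $k\circ\beta'$, where $\beta'$ is a finite partition refining $\beta$. If the approximation is good enough, \eqref{near} and \eqref{ax} give $\alpha$ such that the laws of $(\beta,\alpha_S)$ and $(\beta,\alpha'_S)$ are within $2\eps$. So $X$ is e.c. \qed

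\section{Uniform moduli: proof of Theorem \ref{A}(2)}

\subsection*{From forests to moduli}
As in \cite{GST}, we couple along a random forest. Given $S$ and $\eps$, choose an invariant random forest $T$ and a finite set $W\supseteq S\cup\{1\}$ such that, with probability at least $1-\eps$, the set $S\cup\{1\}$ lies in a subtree of $T$ with vertices in $W$. Put $F=W^{-1}W$. We show that $(F,|W|)$ is a modulus for every alphabet.

Let $\kappa$ be a kernel and fix $x$. For $g\in\Gamma$ let $m_g$ be the marginal of $g\kappa_{g^{-1}x}$ on $gF$. Couple $m_g$ and $m_h$ as follows. On $gF\cap hF$ use the canonical maximal coupling, which puts the common part of the two marginals on the diagonal and couples the remainders independently. Extend it conditionally independently to the other coordinates.

Given $T$, let $(P_g)_{g\in\Gamma}$, with $P_g\in A^{gF}$, be the tree-indexed Markov field with these edge couplings, independent on different components. Let $\lambda_x$ be the law of $(P_g(g))_{g\in\Gamma}$, averaged over $T$. Every step is measurable and commutes with translations, so $\lambda$ is an equivariant kernel.

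If $g,h\in W$, then $S\subseteq gF\cap hF$ and $g^{-1}h\in F$. If they are adjacent in $T$, the probability that $P_g|_S\ne P_h|_S$ is at most $\|\kappa_{g^{-1}x}-g^{-1}h\,\kappa_{h^{-1}x}\|_F$. The integral of this over $x$ is at most $\df_F(\kappa)$. When there is no such disagreement along the subtree, $P_s(s)=P_1(s)$ for all $s\in S$. Since $P_1|_S$ has law $\kappa_x|_S$, we obtain $d_S(\kappa,\lambda)\le\eps+|W|\df_F(\kappa)$.

\subsection*{From moduli to forests}
We use Tseitin's parity contradictions and three known results.
\begin{itemize}
\item A finite graph $H$ of tree-width at least $k$ has a \emph{haven}. This is a choice of a component $b(Z)$ of $H-Z$ for each set $Z$ of at most $k$ vertices, with $b(Z')\subseteq b(Z)$ whenever $Z\subseteq Z'$ \cite{ST}.
\item A graph has tree-width less than $k$ if all its finite subgraphs do (Thomas; see \cite{KT}).
\item A locally finite Borel graph whose components have bounded tree-width generates a treeable equivalence relation \cite{CPTT}.
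\end{itemize}

Let $S\ni1$ be finite and symmetric, and let $G$ be the graph on $\Gamma$ with edges $\{g,gs\}$, $s\in S\setminus\{1\}$. Suppose $(F,C)$ is a modulus for $(A,S,\eps)$ for all $A$. We may assume $S\subseteq F$. Put $k=|F^{-1}F|$ and fix $N$.

Consider all triples $(H,b,o)$, where $H\subseteq G$ is a connected subgraph with at most $N$ vertices and tree-width at least $k$, $b$ is a haven as above, and $o$ is a vertex of $H$. A label at $v\in\Gamma$ specifies, for each triple with $v\in H$, bits $z_{v,e}\in\Z/2$ indexed by the edges $e$ of $H$ at $v$. These bits must sum to $1$ if $v=o$ and to $0$ otherwise. Translation identifies the labels at all vertices with one finite alphabet $A$.

Call an edge $e=\{v,w\}$ \emph{bad} for a labeling if $z_{v,e}\ne z_{w,e}$ for some triple containing $e$. The bits of a triple have odd total. So in every labeling, each such $H$ contains a bad edge.

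For $Z\subseteq\Gamma$ with $|Z|\le k$ we define $m_Z\in\Prob(A^Z)$. Independently for each triple, pick $w\in b(Z\cap H)$ and take a uniformly random $z\in(\Z/2)^{E(H)}$ satisfying the parity conditions at all vertices other than $w$. Solutions exist, for example the indicator of a path from $o$ to $w$. Set $z_{v,e}=z_e$ for $v\in Z\cap H$.

Another choice $w'$ changes the solution set by adding a path from $w$ to $w'$ inside $b(Z\cap H)$, and no edge of that path meets $Z$. So $m_Z$ does not depend on the choices. The family $(m_Z)$ therefore commutes with translations and, by the haven property, with restrictions.

Extend $m_{F^{-1}F}$ arbitrarily to a measure $\kappa$ on $A^\Gamma$, viewed as a kernel over the one-point action. Then $\df_F(\kappa)=0$, and $\kappa$-almost surely no edge at $1$ is bad. The modulus gives an invariant random labeling in which, with probability at least $1-\eps$, no edge at $1$ is bad. Delete the bad edges and take a weak subsequential limit as $N\to\infty$. The result is an invariant random subgraph $G'\subseteq G$ of tree-width less than $k$, which contains all edges at $1$ with probability at least $1-\eps$.

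On the product of the law of $G'$ with a free p.m.p.\ action, join $x$ to $s^{-1}x$ when $\{1,s\}\in G'(x)$. This graph is locally finite and its components have bounded tree-width, so its connectedness relation has a treeing. Pulling the treeing back by $g\mapsto g^{-1}x$ gives an invariant random forest with the same components as $G'$. Hence $\Gamma$ is approximately treeable. \qed

\section{Polygons of groups: proof of Theorem \ref{B}}

To rule out a model companion we need one fixed alphabet. We construct linear equations over a field of Laurent series whose inconsistency appears only in an arbitrarily deep coefficient. On suitable subcomplexes, called cores, an approximate solution can be improved one coefficient at a time \emph{without shrinking the subcomplex}, until the inconsistency is reached. Every dense enough invariant random set of faces contains a core with positive probability. The local step is a row--column test for bivariate polynomials, of the kind used in coding theory \cite{PS}.

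\subsection{The complex and the representation}
Fix $p\ge4$ and put $h=p-3$, $D=2^h$ and $\eta=1/(16p)$. Let $\F$ be a field of characteristic $2$ and finite order $q$, large in terms of $p$. For $i\in\Z/p$ let $G_i$ be a copy of $(\F,+)$, and let
\[
\Gamma=\Gamma_{p,q}=\langle G_i\ (i\in\Z/p)\mid[G_i,G_{i+1}]=1\rangle,\qquad H_i=G_i\times G_{i+1}.
\]
This is a right-angled Coxeter group.

Let $\Delta$ be the complex with a $p$-gonal face for each $g\in\Gamma$, edges $gG_i$ and vertices $gH_i$, where incidence is given by inclusion. It is the standard right-angled building: a product of two trees if $p=4$, and a CAT$(-1)$ complex if $p\ge5$ (see \cite{Da}). In particular $\Delta$ is contractible, and $\Gamma$ is hyperbolic for $p\ge5$. The link of $gH_i$ is the complete bipartite graph $K_{q,q}$. Its edge $(a,b)\in G_i\times G_{i+1}$ is the face $gab$, which joins the link vertices $gbG_i$ and $gaG_{i+1}$. All coefficients below have characteristic $2$, so the coboundary $d$ needs no signs.

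Regard the elements of $\Z/p$ as players. Two distinct players play one game if they are not adjacent on the cycle, so each plays $h$ games. Let $\mathcal T$ be the set of \emph{outcomes}, meaning choices of a winner for every game. Let $s_i(\tau)$ be the number of games that $i$ wins in $\tau$, and call $i$ \emph{unbeaten} if $s_i(\tau)=h$. Two unbeaten players must be adjacent. Since $p\ge4$, the set of unbeaten players is empty, a singleton, or a pair $\{i,i+1\}$.

Let $V$ be the vector space over $\F((t^{-1}))$ with basis $[\tau]$, $\tau\in\mathcal T$, and put $O=\F[[t^{-1}]]$. Number the games of player $i$ by $0,\dots,h-1$. If $i$ loses its $r$th game in $\tau$, let $N_{i,r}[\tau]=[\tau']$, where $\tau'$ is $\tau$ with that game reversed. Otherwise let $N_{i,r}[\tau]=0$. These operators have square zero, and operators belonging to different games commute. Let $a\in G_i$ act on $V$ by
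\[
\prod_{r=0}^{h-1}\big(1+a^{2^r}\,t\,N_{i,r}\big).
\]
The maps $a\mapsto a^{2^r}$ are additive, and $i$ and $i+1$ have no game in common. So this defines a representation of $\Gamma$. The $O$-lattices
\[
L_{G_i}=\bigoplus_\tau t^{s_i(\tau)}O[\tau],\qquad L_{H_i}=\bigoplus_\tau t^{s_i(\tau)+s_{i+1}(\tau)-h}O[\tau]
\]
are invariant under $G_i$ and $H_i$ respectively. Hence $L_{g\sigma}=gL_\sigma$ defines a lattice for every edge and vertex, and $L_v\subseteq L_e$ when $v$ is an endpoint of $e$. For a face $g$ and $w\in V$, let $\ell_{g,\tau}(w)\in\F$ be the coefficient of $t^h[\tau]$ in $g^{-1}w$.

\begin{lemma}\label{alg}
\leavevmode
\begin{enumerate}
\item[(a)] Let $e=gG_i$ and $w\in L_e$. Then $\ell_{g,\tau}(w)=0$ unless $i$ is unbeaten in $\tau$. Each function $a\mapsto\ell_{ga,\tau}(w)$ on $G_i$ is a polynomial of degree less than $D$. If there are $D$ faces $f$ at $e$ with $\ell_{f,\tau}(w)=0$ for all $\tau$, then $w\in t^{-1}L_e$.
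\item[(b)] Let $v=gH_i$. Then $\ell_{g,\tau}$ vanishes on $L_v$ unless $i$ and $i+1$ are both unbeaten in $\tau$. For each $\tau$ in which both are unbeaten, let $Q_\tau(a,b)$ be a polynomial of degree less than $D$ in each variable. Then some $w\in L_v$ satisfies $\ell_{gab,\tau}(w)=Q_\tau(a,b)$ for all these $\tau$ and all $(a,b)\in H_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $g=1$. The vanishing statements follow from the exponents in the definition of the lattices. For $w$ in either lattice, let $\bar w(\tau)$ be the coefficient of the highest power of $t$ that the lattice allows in coordinate $\tau$. For $J\subseteq\{0,\dots,h-1\}$ put $n(J)=\sum_{r\in J}2^r$.

Suppose $i$ is unbeaten in $\tau$, and let $\tau_J$ be obtained by reversing the games of $i$ numbered by $J$. Since $a$ is its own inverse in $G_i$, for $w\in L_e$ we have
\[
\ell_{a,\tau}(w)=\sum_J a^{n(J)}\,\bar w(\tau_J).
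\]
The exponents $n(J)$ are the distinct integers $0,\dots,D-1$, and every outcome is of the form $\tau_J$. This proves (a). Likewise, if $i$ and $i+1$ are unbeaten and $w\in L_v$, then
\[
\ell_{ab,\tau}(w)=\sum_{J,J'}a^{n(J)}b^{n(J')}\,\bar w(\tau_{J,J'}),
\]
where $J'$ numbers the reversed games of $i+1$. Distinct triples $(\tau,J,J')$ give distinct outcomes $\tau_{J,J'}$, so these coefficients can be prescribed freely. This proves (b).
\end{proof}

\subsection{Cores}
Identify the edge set of $K_{q,q}$ with $\F^2$, so that its vertices are the rows and columns. Call a subgraph $R$ \emph{rigid} if:
\begin{itemize}
\item it has minimum degree at least $D$ and contains $K_{D+1,D+1}$;
\item every function $E(R)\to\F$ that is given on each row and each column by a polynomial of degree less than $D$ is the restriction of a polynomial $Q(a,b)$ of degree less than $D$ in each variable.
\end{itemize}
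Rigidity is invariant under translations of $\F^2$, so it makes sense in the links of $\Delta$. A \emph{core} is a nonempty set of faces such that, in the subgraph it determines in each link, every component containing an edge is rigid.

\begin{lemma}\label{rigid}
Let $q$ be large. Suppose $R\subseteq K_{q,q}$ has at least two vertices, and every partition of its vertices into nonempty sets $Z,Z'$ has more than $\eta(|Z||Z'|+q)$ crossing edges. Then $R$ is rigid.
\end{lemma}

\begin{proof}
All degrees exceed $\eta q\ge D$, so $R$ has more than $\eta^2q^2$ edges. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, for large $q$ it contains $K_{w,w}$, where $w=D/\eta>D$.

Given a function as in the definition, interpolate it by a polynomial $Q$ on a $D\times D$ part of this $K_{w,w}$. Let $Z$ be the set of vertices of $R$ whose one-variable polynomial is the corresponding restriction of $Q$. It contains the vertices of the $D\times D$ part, and it contains every vertex with $D$ neighbors in $Z$. Hence $|Z|\ge w$. If its complement $Z'$ were nonempty, there would be fewer than $D|Z'|\le\eta|Z||Z'|$ crossing edges. So $Z'$ is empty.
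\end{proof}

\begin{lemma}\label{core}
An invariant random set of faces that contains the face $1$ with probability greater than $1/4$ contains a core with positive probability.
\end{lemma}

\begin{proof}
Delete faces in infinitely many rounds, cycling through $i\in\Z/p$. In a round of type $i$, each vertex $gH_i$ examines its current link. It looks for a partition of one component into nonempty sets $Z,Z'$ with at most $\eta(|Z||Z'|+q)$ crossing faces. If there are such partitions, it independently chooses one uniformly at random and deletes the crossing faces. The law of the whole process is invariant.

A fixed vertex $v$ makes fewer than $2q$ cuts, since each increases the number of components of its link. Each pair of link vertices is separated by at most one cut. So $v$ deletes at most
\[
\eta\Big(\binom{2q}{2}+2q^2\Big)\le4\eta q^2
\]
faces. The stabilizer of $v$ is transitive on the $q^2$ faces at $v$, so each of them is deleted by $v$ with probability at most $4\eta$. A face has $p$ vertices, so it is deleted with probability at most $4p\eta=1/4$.

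Thus some face survives with positive probability. Every link is finite, so it eventually stops changing, and then it admits no further cut. By Lemma \ref{rigid}, the set of surviving faces is a core whenever it is nonempty.
\end{proof}

\subsection{Descent on a core}
Fix an outcome $\tau_0$ in which $0$ and $1$ are unbeaten. Let $\pi:\Gamma\to H_0=\F^2$ be the retraction killing the other $G_i$, and let $\psi(a,b)=a^Db^D$. For $u\in\F^2$ define $x_u\in C^2(\Delta,V)$ by
\[
x_u(g)=\psi(\pi(g)+u)\,t^h\,g[\tau_0].
\]
The group acts on cochains by $(gc)(\sigma)=g\,c(g^{-1}\sigma)$, and $gx_u=x_{u+\pi(g)}$.

\begin{lemma}\label{descent}
Let $\mathcal C$ be a core, $u\in\F^2$ and $r\ge0$ an integer. There is no function $c$ on the edges of the faces in $\mathcal C$ such that $c(e)\in t^rL_e$ for all $e$ and $dc=x_u$ on $\mathcal C$.
\end{lemma}

\begin{proof}
Suppose there is one, with $r$ minimal. For $g\in\mathcal C$ put $y_i(g,\tau)=\ell_{g,\tau}(t^{-r}c(gG_i))$. By Lemma \ref{alg}(a),
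\begin{equation}\label{face}
\sum_{i\text{ unbeaten in }\tau}y_i(g,\tau)=\ell_{g,\tau}(t^{-r}x_u(g)).
\end{equation}

Suppose first that $r=0$. Take a face $g\in\mathcal C$ and a copy of $K_{D+1,D+1}$ formed by faces of $\mathcal C$ in the link of $gH_0$. On this grid, \eqref{face} for $\tau_0$ reads
\[
P_b(a)+P'_a(b)=(a+a_0)^D(b+b_0)^D,
\]
where $(a_0,b_0)=\pi(g)+u$ and the polynomials $P_b,P'_a$ have degree less than $D$. Take the $D$th divided difference in both variables. The left side gives $0$ and the right side gives $1$, a contradiction.

So $r\ge1$, and the right side of \eqref{face} is zero. Hence $y_i=0$ if $i$ is the only unbeaten player, and $y_i=y_{i+1}$ if $i$ and $i+1$ are both unbeaten.

Let $R$ be a rigid component in the link of $v=gH_i$, and let $i,i+1$ be unbeaten in $\tau$. On $R$, consider the function
\[
(a,b)\mapsto y_i(gab,\tau)=y_{i+1}(gab,\tau).
\]
By Lemma \ref{alg}(a), the first expression has degree less than $D$ in $a$ for fixed $b$. The second has degree less than $D$ in $b$ for fixed $a$. Rigidity and Lemma \ref{alg}(b) give $w_{v,R}\in L_v$ with
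\[
\ell_{f,\tau}(w_{v,R})=y_i(f,\tau)=y_{i+1}(f,\tau)
\]
for every face $f$ of $R$ and every such $\tau$.

Let $e$ be an edge of the core with endpoints $v,v'$, and let $R,R'$ be the components containing $e$ in their links. Put
\[
c'(e)=c(e)+t^r(w_{v,R}+w_{v',R'}).
\]
The two edges of a face of $\mathcal C$ at a vertex lie in the same component of the link. So the added terms cancel in pairs, and $dc'=x_u$ on $\mathcal C$.

We claim that $\ell_{f,\tau}(t^{-r}c'(e))=0$ for all $\tau$ whenever $f\in\mathcal C$ and $e=fG_i$. If $i$ is beaten, or is the only unbeaten player, all three terms vanish. If $i$ and one of its neighbors are unbeaten, one vertex term equals $y_i(f,\tau)$ and the other vanishes by Lemma \ref{alg}(b). This proves the claim.

At least $D$ faces of $\mathcal C$ contain $e$, so Lemma \ref{alg}(a) gives $c'(e)\in t^{r-1}L_e$. This contradicts the minimality of $r$.
\end{proof}

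\subsection{The group $\Gamma_{p,q}$ is not kernel stable}
Write $V=M\oplus V_0$, where $M=\bigoplus_\tau\F[t][\tau]$ and $V_0=\bigoplus_\tau t^{-1}O[\tau]$. The subgroup $M$ is $\Gamma$-invariant, so $\Gamma$ acts on the compact group $\overline V=V/M$. For an edge or vertex $\sigma$, let $U_\sigma$ be the image of $t^{-h-1}L_\sigma$ in $\overline V$. It is an open subgroup, so the alphabet
\[
A=\prod_{i\in\Z/p}\overline V/U_{H_i}
\]
is finite. A cochain $\varphi\in C^0(\Delta,\overline V)$ gives a labeling $a_\varphi(g)=(g^{-1}\varphi(gH_i)+U_{H_i})_i$, and $\varphi\mapsto a_\varphi$ is equivariant.

As $\Delta$ is a contractible $2$-complex, there are $b_u\in C^1(\Delta,V)$ with $db_u=x_u$. Let
\[
X_n=\{(u,c)\in\F^2\times C^1(\Delta,\overline V):dc=t^{-n}x_u\bmod M\},\qquad g(u,c)=(u+\pi(g),gc).
\]
The fiber over $u$ is a coset of the compact group of cocycles. Choosing $u$ uniformly, and then $c$ by Haar measure on the fiber, gives an invariant probability measure on $X_n$. The solutions $\varphi$ of
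\begin{equation}\label{phi}
c+d\varphi=t^{-n}b_u\bmod M
\end{equation}
form a coset of the constant cochains. Let $\kappa^n_{(u,c)}$ be the law of $a_\varphi$ for a Haar-random solution.

Given $g$ and $u$, write $gb_u+b_{u+\pi(g)}=d\zeta$ with $\zeta\in C^0(\Delta,V)$. Then $\kappa^n_{g(u,c)}$ is the law of $a_{g\varphi+t^{-n}\zeta}$. On any fixed finite set this labeling equals $ga_\varphi$ once $n$ is large. So $(\kappa^n)$ is asymptotically equivariant.

Given $(u,c)\in X_n$ and any $a\in A^\Gamma$, each face $g$ proposes the coset $g\cdot a(g)_i\in\overline V/U_v$ for its vertex $v=gH_i$. Call a face \emph{good} if:
\begin{itemize}
\item at each of its vertices $v$, all faces at $v$ propose the same coset $\varphi(v)+U_v$;
\item $(c+d\varphi)(e)\in U_e$ for each of its edges $e$.
\end{itemize}
The second condition does not depend on the representatives $\varphi(v)$, since $U_v\subseteq U_e$. The definition is equivariant, and goodness of the face $1$ depends only on $c$ and $a|_S$, where $S=\bigcup_iH_i$. By \eqref{phi}, for large $n$ the face $1$ is good $\kappa^n$-almost surely.

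Suppose $\Gamma$ were kernel stable. Then for some $n>h$ there would be an invariant measure on $X_n\times A^\Gamma$ under which the face $1$ is good with probability greater than $1/4$. By Lemma \ref{core}, some $(u,c,a)$ has a core $\mathcal C$ of good faces. On its edges, lift $(c+d\varphi)(e)$ to $\tilde c(e)\in t^{-h-1}L_e$. For $g\in\mathcal C$, both $d\tilde c(g)$ and $t^{-n}x_u(g)$ lie in $gV_0$, and they are congruent modulo $M=gM$. So they are equal. Now $t^n\tilde c$ contradicts Lemma \ref{descent} with $r=n-h-1$. By Theorem \ref{A}(1), the model companion does not exist for $\Gamma_{p,q}$.

\subsection{Other vertex groups}
Fix such a $q$ and call it $q(p)$. The kernel of $\Gamma_{p,q}\to\prod_iG_i$ has finite index, so by (G3) the model companion does not exist for it either.

For any vertex groups $G_i'$, the kernel of the map from the graph product to $\prod_iG_i'$ is the fundamental group of the polyhedral product of the pairs $(\operatorname{Cone}G_i',G_i')$ \cite{PV}. This space is functorial in the underlying \emph{sets} $G_i'$. If $|G_i'|\ge q$, the set $G_i$ is a retract of $G_i'$. Hence the kernel for $(G_i)$ embeds in the kernel for $(G_i')$, and (G3) proves Theorem \ref{B}. The group $\Fr_2\times\Fr_2$ is the case $p=4$, $G_i'=\Z$. \qed

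\section{Measure subgroups: proof of Theorem \ref{C}}

We show that kernel stability passes from $\Gamma$ to $\Lambda$. Let $\Gamma$ act on the left and $\Lambda$ on the right of $\Omega$, with fundamental domains $D_\Gamma$, of measure $1$, and $D_\Lambda$. Multiplying by $[0,1]$, we may assume $\Omega$ is nonatomic. Let $\kappa^n:Y_n\to\Prob(A^\Lambda)$ be asymptotically $\Lambda$-equivariant.

On $\Omega_n=\Omega\times Y_n$ put $g(\omega,y)l=(g\omega l,l^{-1}y)$. For $u=(\omega,y)$, let $\kappa^n[u]$ be the law of the labeling $ul\mapsto a(l)$ of $u\Lambda$, where $a$ has law $\kappa_y^n$. For $l\in\Lambda$ and finite $S\subseteq\Lambda$,
\begin{equation}\label{base}
\int_{Y_n}\|\kappa^n[u]-\kappa^n[ul]\|_{uS}\,dy=\int_{Y_n}\|\kappa^n_y-l\kappa^n_{l^{-1}y}\|_S\,dy\longrightarrow0.
\end{equation}

Let $P$ be a Poisson process on $D_\Lambda$, give its points $z$ independent marks $y_z\in Y_n$, and put $\Pi=\bigcup_{z\in P}(z,y_z)\Lambda$. This is the Poisson process on $\Omega_n/\Lambda$, viewed as a union of orbits. Its law is therefore $\Gamma$-invariant. The Mecke formula gives, for measurable $f\ge0$,
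\begin{equation}\label{mecke}
\E\sum_{u\in\Pi}f(u,\Pi)=\int_{\Omega_n}\E f(u,\Pi\cup u\Lambda)\,du .
\end{equation}
In particular $N=|\Pi\cap(D_\Gamma\times Y_n)|$ has mean $1$. Fix a Borel linear order on $D_\Gamma$ and translate it to each $gD_\Gamma$. Give the $j$th point of $\Pi\cap(gD_\Gamma\times Y_n)$ the \emph{address} $(g,j)\in\Gamma\times\N$. Addresses are equivariant. Like $N$, they depend only on $P$ and not on the marks.

Label the orbits in $\Pi$ independently, with laws $\kappa^n[(z,y_z)]$. Write each label at its address and put a fixed letter at unused addresses. Let $K^n_\Pi\in\Prob(A^{\Gamma\times\N})$ be the resulting law.

The measure $g^{-1}K^n_{g\Pi}$ arises in the same way, with each base point $(z,y_z)$ moved by an element of $\Lambda$ depending only on $g$ and $z$. A finite set of addresses meets only finitely many orbits. Conditioning on $P$, and using \eqref{base} and dominated convergence, we get
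\[
\E\|g^{-1}K^n_{g\Pi}-K^n_\Pi\|_W\to0\qquad\text{for all $g\in\Gamma$ and finite }W\subseteq\Gamma\times\N.
\]
Apply kernel stability of $\Gamma$ to the alphabets $A^j$, $j\in\N$, and diagonalize. This gives $\Gamma$-equivariant maps $\Pi\mapsto L^n_\Pi$ with $\E\|L^n_\Pi-K^n_\Pi\|_W\to0$ for all finite $W$.

For $u\in\Pi$, let $L^n[u,\Pi]\in\Prob(A^\Lambda)$ be the law under $L^n_\Pi$ of the letters at the addresses of $ul$, $l\in\Lambda$. Put
\[
J_n(u)=\E\,L^n[u,\Pi\cup u\Lambda],\qquad\lambda^n_y=\int_{D_\Gamma}J_n(\omega,y)\,d\omega .
\]
By \eqref{mecke}, $J_n$ is defined almost everywhere, and it satisfies $J_n(gul)=l^{-1}J_n(u)$. Since $D_\Gamma l$ is also a fundamental domain for $\Gamma$, the kernel $\lambda^n$ is $\Lambda$-equivariant. By convexity and \eqref{mecke},
\[
d_S(\kappa^n,\lambda^n)\le\E\sum_{u=(\omega,y)\in\Pi,\ \omega\in D_\Gamma}\|L^n[u,\Pi]-\kappa^n_y\|_S .
\]
If $u\in(z,y_z)\Lambda$, its term is at most
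\[
\|L^n_\Pi-K^n_\Pi\|_W+\|\kappa^n[(z,y_z)]-\kappa^n[u]\|_{uS},
\]
where the finite set $W$ of addresses of $uS$ does not depend on the marks. So the sum tends to zero in probability. It is bounded by the integrable variable $N$, and hence $d_S(\kappa^n,\lambda^n)\to0$. \qed

\section{Two further obstructions: proof of Theorem \ref{D}}

\subsection{Exactness}
Suppose $T_\Gamma^*$ exists and $\Gamma$ is not exact. Directed unions of exact groups are exact, so by (G3) we may assume $\Gamma$ is finitely generated. Its Cayley graph then fails property A.

By Elek's theorem \cite{El}, there are $\delta>0$ and nonempty finite subgraphs, one for each $n$, in which every nonempty set $E$ of at most $n$ vertices has vertex boundary larger than $\delta|E|$. Iterating this expansion a fixed number of times and reindexing, we find a ball $W\subseteq\Gamma$ and nonempty finite sets $C_n\subseteq\Gamma$ with
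\[
|EW\cap C_n|\ge8|E|\qquad\text{for all }E\subseteq C_n\text{ with }|E|\le n.
\]
Put $N=|C_n|$, $r=4|W|^2$ and $\eta=1/(100|W|)$. Fix a finite field $A$ of order $q\ge101r^2$.

At each $v\in C_n$ place four linear forms in the unknowns $a(w)$, $w\in vW\cap C_n$, with independent uniform coefficients in $A$. A set of $s\le n$ forms involves at least $2s$ unknowns. So it satisfies a linear relation with all multipliers nonzero with probability at most $q^sq^{-2s}$. A minimal dependent set is connected in the graph that joins forms sharing an unknown, and this graph has degree at most $r$. A given form lies in at most $r^{2s}$ connected sets of size $s$. Delete all forms lying in a minimal dependent set of size at most $n$. Each form is deleted with probability at most $\sum_{s\ge1}(r^2/q)^s\le1/100$.

Now select each $g\in\Gamma$ independently with probability $\eta/N$, and put an independent copy of this system on $gC_n$ for each selected $g$. Delete the forms of a copy at $v$ if $vW$ meets another copy. This affects each form with probability at most $|W|\eta=1/100$. Afterwards each site carries at most four forms, and different copies use disjoint unknowns. So any set of at most $n$ remaining forms is linearly independent.

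Turn the forms into equations by choosing independent uniform right sides. The resulting system is encoded by a measure $\nu_n\in\mathcal M(B)$, for an alphabet $B$ independent of $n$. Alternatively, choose $a\in A^\Gamma$ uniformly and use the values of the forms at $a$ as right sides. This gives $m_n\in\mathcal M(B\times A)$, under which $a$ solves every equation. By linear independence, the projection of $m_n$ agrees with $\nu_n$ on every set of at most $n/4$ sites. Pass to a subsequence along which $m_n$ converges. By (G2), there are invariant lifts of $\nu_n$ for which the expected number of violated equations at the identity tends to zero.

On the other hand, by Markov's inequality a given copy keeps at least $3N$ equations with probability at least $0.9$. With uniform right sides, the probability that some assignment satisfies $2N$ of its equations is at most $2^{4N}q^Nq^{-2N}\le0.1$. So with probability at least $0.8$, every assignment violates at least $N$ equations of that copy. Join any invariant lift of $\nu_n$ with the selection of copies, relatively independently over $\nu_n$. By mass transport, the expected number of violated equations at the identity is at least $(\eta/N)\cdot0.8N=0.8\eta$. This is a contradiction. \qed

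\subsection{Relative property (T)}
We adapt the cohomological obstruction that Ioana, Spaas and Wiersma \cite{ISW} used for lifting properties of group C$^*$-algebras.

Suppose $\Gamma$ is kernel stable, and let $\omega:\Gamma^3\to\R$ be an invariant homogeneous cocycle whose class restricts nontrivially to $\Lambda$. Then $\omega(z)\ne0$ for some $z\in H_2(\Lambda,\Z)$. The cochain $b(g,h)=\omega(1,g,h)$ satisfies $db=\omega$. For $\theta>0$ let
\[
X_\theta=\{c:\Gamma^2\to\R/\Z\ :\ dc=\theta\omega\bmod1\}.
\]
This is a coset of a compact group, and its Haar measure is invariant.

Fix $m\in\N$. Given $c\in X_\theta$, take a Haar-random solution $\varphi:\Gamma\to\R/\Z$ of $c=\theta b+d\varphi$, and round its values down to $A=\frac1m\Z/\Z$. Let $\kappa_c$ be the law of the rounded labeling. For $g\in\Gamma$ write $gb-b=d\zeta$ with $\zeta$ real-valued. Then $\kappa_{gc}$ is obtained by rounding $g\varphi+\theta\zeta$. Each value of $\varphi$ is uniform, so $\df_F(\kappa)\to0$ as $\theta\to0$, for every $F$.

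Fix a finite set $S$. For all small $\theta$, kernel stability gives an invariant random pair $(c,a)$ such that, with probability at least $1-1/m$, all the values $(c-da)(1,s)$, $s\in S$, are within $2/m$ of $0$. Let $\sigma$ be the law of $c-da$, an invariant measure on $X_\theta$. On $L^2(X_\theta,\sigma)$ define
\[
(\rho(g)f)(c)=e^{2\pi i\,c(1,g)}f(g^{-1}c).
\]
Then $\rho(g)\rho(h)=e^{2\pi i\theta\omega(1,g,gh)}\rho(gh)$. So conjugation by $\rho$ is a unitary representation on the Hilbert--Schmidt operators. The projection onto the constants is as nearly $S$-invariant as we like if $m$ is large.

For suitable $S$ and $m$, relative property (T) therefore gives a nonzero Hilbert--Schmidt operator $T$ commuting with $\rho(\Lambda)$. An eigenspace of $T^*T$ for a nonzero eigenvalue is $\rho(\Lambda)$-invariant, of some finite dimension $k\ge1$. Taking determinants shows that $k\theta\omega|_\Lambda$ is a coboundary modulo $1$. Hence $\theta\omega(z)$ is rational for all small $\theta$, which is absurd. \qed

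\medskip
For example, $\Z^2$ has relative property (T) in $\Z^2\rtimes\SL_2(\Z)$ \cite{BHV}. The signed area of the triangle $(g_0\cdot0,g_1\cdot0,g_2\cdot0)$ is an invariant cocycle, and its class is nonzero on $\Z^2$. So the model companion does not exist for $\Z^2\rtimes\SL_2(\Z)$.

\section{Proof of Corollary \ref{E}}

(1) If the graph is chordal, the kernel of the map onto the direct product of the vertex groups is free \cite[Theorem 4.3]{PV}. So $\Gamma$ is approximately treeable by (G3), and $T_\Gamma^*$ exists. Otherwise the graph has an induced cycle of length at least $4$, and Theorem \ref{B} applies.

(2) If $3g-3+n\le1$, the group is finite or virtually free, hence approximately treeable. Otherwise the surface contains an essential five-holed sphere or two-holed torus, so its curve graph contains an induced pentagon. By Koberda's theorem \cite{Ko}, high powers of the Dehn twists about these five curves generate the right-angled Artin group of the pentagon. Now apply Theorem \ref{B}.

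(3) If one factor is amenable, use (G3). Suppose neither is. By Gaboriau and Lyons \cite{GL}, each $\Gamma_i$ has a free p.m.p.\ action whose orbit relation $\mathcal R_i$ contains the orbits of a free action of $\Fr_2$. Let $\Gamma_i$ act on the first coordinate of $\mathcal R_i$ and $\Fr_2$ on the second. This exhibits $\Fr_2$ as a measure subgroup of $\Gamma_i$. So $\Fr_2\times\Fr_2$ is a measure subgroup of $\Gamma_1\times\Gamma_2$, and Theorems \ref{B} and \ref{C} apply.

(4) By Theorem \ref{C} we may divide by the center and assume that the Lie group $G$ is linear. It receives a homomorphism with finite kernel and closed image from $\SL_3(\R)$ or from $\SL_2(\R)\times\SL_2(\R)$. This is clear if $G$ has two noncompact simple factors. Otherwise use \cite[\S1.6]{BHV} and the inclusion $\SL_2\times\SL_2\le\mathrm{Sp}_4$. Hence $G$ contains a discrete copy of $\Z^2\rtimes\SL_2(\Z)$ or of $\Fr_2\times\Fr_2$. Left and right translation on $G$ make every discrete subgroup a measure subgroup of every lattice. Theorems \ref{B}, \ref{C} and \ref{D}(2) finish the proof. \qed

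\end{document}
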